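\documentclass[11pt,leqno]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Measurable holomorphic and harmonic functions without towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weiss proved that every free probability preserving action of $\C$ carries a measurable function which is entire and non-constant on almost every orbit. We determine exactly when the same is true for an arbitrary lamination by Riemann surfaces with an arbitrary probability measure. If the measure is ergodic and charges no leaf, such a function exists if and only if the leaves do not have two ends. In every dimension at least two, the same condition governs the existence of measurable harmonic functions and the measurable solvability of elliptic equations with unique continuation. No amenability is assumed. For a group acting properly and cocompactly on a non-compact manifold which is not two-ended, we obtain from every free probability preserving action an invariant measure on the harmonic functions with dense orbits. This includes groups with property (T).
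\end{abstract}

\section*{Introduction}
A group of isometries of a Riemannian manifold $M$ acts on the harmonic functions on $M$ by $T_gu(m)=u(g^{-1}m)$. In the same way, a group of automorphisms of a Riemann surface acts on its holomorphic functions. The best understood case is that of the translations of $\C$, where Birkhoff \cite{B} found an entire function with a dense orbit. In response to a question of Mackey, Weiss \cite{W} showed that every free probability preserving action of $\C$ carries a measurable function which is entire and non-constant along almost every orbit. Gl\"ucksam and Weiss \cite{GW} solved a problem of Dinh and Sibony \cite{DS} by showing that these entire functions can have dense orbits, and they treated $\C^d$ as well. The growth of such functions is studied in \cite{BGLS,Gl}, and functions that separate orbits in \cite{DuS}. Slutsky, Sodin and Wennman \cite{SSW} proved equivariant versions of the theorems of Weierstrass and Mittag-Leffler for free Borel actions of $\C$, and solved the Poisson equation equivariantly for free Borel actions of $\R^d$.

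These constructions exhaust the orbits by nested compact sets, called towers or toasts, and apply an approximation theorem on each set. A free probability preserving action of a non-amenable group has no such exhaustion. For the automorphism group of the disk, particular invariant measures on holomorphic functions were found by Buhovsky and by Ivrii and Kreitner, who also determined their minimal growth; see \cite{IK}.

Mackey's question makes sense on every space which is measurably partitioned into manifolds, and we will answer it in this generality, for harmonic functions and for holomorphic functions of one variable. Take a lamination with leaves of dimension at least two, and any probability measure on it. Theorem \ref{thm:main} says that \emph{a measurable function which is harmonic and non-constant on almost every leaf exists if and only if, outside a null set of leaves, no leaf is compact and one can measurably choose a point in each two-ended leaf}. In that case every leafwise elliptic equation whose adjoint has unique continuation is measurably solvable. For Riemann surfaces the same condition is equivalent to the existence of a measurable non-constant holomorphic function, and to the measurable Weierstrass theorem. This is the measurable form of the theorem of Behnke and Stein \cite{BS}, and it applies to every holomorphic foliation by curves. It should be contrasted with Garnett's theorem \cite{Ga}, by which bounded measurable leafwise harmonic functions on a compact foliated manifold are constant on almost every leaf for a harmonic measure.

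For groups we obtain dense orbits. Let $G$ act properly and cocompactly by isometries on a non-compact manifold $M$. Theorem \ref{thm:groups} says that \emph{if $M$ does not have two ends, then every free probability preserving action of $G$ maps equivariantly to the harmonic functions on $M$ with dense orbits, while if $M$ has two ends, only the constants carry invariant probability measures}. The positive part covers all symmetric spaces of non-compact type, and it holds for solutions of other invariant elliptic equations too.

In place of towers we use a forest of one-ended trees, along which the right-hand side of an equation is pushed to infinity. One step of this process is Runge's pole pushing, in the form given to it by Lax \cite{L} and Malgrange \cite{Mal}. Each step leaves an error, and the errors spread to regions that were already treated. The main point is that they can be removed by a convergent iteration along the same forest. Such forests were developed for other purposes in \cite{CMT,CGMT}. The maximum principle shows that they are also necessary here.

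Section 1 describes laminations and the forests, and Section 2 contains the construction. In Section 3 we deduce a Borel version of the main theorem, with no exceptional leaves. Section 4 decides when the forests exist almost everywhere, and the two theorems above are proved in Section 5.

\section{Laminations and their drains}
Let $B_r$ be the open ball of radius $r$ about the origin of $\R^d$. Throughout, $d\ge2$.

\begin{defn}
A {\bf Borel lamination} is a standard Borel space $\cL$, partitioned into connected smooth $d$-manifolds without boundary called {\bf leaves}, together with a standard Borel space $V$ and a Borel map $V\times B_4\to\cL$, $(v,z)\mapsto\phi_v(z)$, such that:
\begin{enumerate}[label=(\roman*)]
\item each $\phi_v$ is a diffeomorphism onto an open subset of a leaf $L_v$;
\item the sets $\phi_v(B_1)$ cover $\cL$;
\item each $\phi_v(B_4)$ meets $\phi_{v'}(B_4)$ for only finitely many $v'$.
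\end{enumerate}
It is a lamination {\bf by Riemann surfaces} if the leaves are Riemann surfaces and the $\phi_v$ are holomorphic.
\end{defn}

A foliation of a manifold is an example. One takes for $V$ the plaques of a locally finite family of flow boxes, each relatively compact in a larger box. The examples which come from group actions appear in Section 5.

A function, metric, vector bundle, section or differential operator on $\cL$ will be called {\bf Borel} if it is smooth on each leaf and its expression in the charts is Borel in $(v,z)$. A bundle is understood to be trivialized over each chart, with Borel transition matrices. We write
$$U_v=\phi_v(B_1),\qquad K_v=\phi_v(\overline{B_2}),\qquad W_v=\phi_v(B_3),\qquad W_H=\bigcup_{v\in H}W_v .$$
Normalizing the copies of one bump function gives a Borel partition of unity $\{\chi_v\}$ with $\supp\chi_v\subset K_v$. We fix a Borel Riemannian metric on the leaves and Borel Hermitian metrics on all bundles. The $L^2$ norm on a leaf is denoted by $\|\cdot\|$, and that on a subset $A$ by $\|\cdot\|_A$.

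Join $v\neq v'$ by an edge if $W_v\cap W_{v'}\ne\emptyset$. This defines a locally finite Borel graph $\cG$ on $V$, with graph distance $\dist$. Its components correspond to the leaves. The $W_v$ form a locally finite cover by connected, relatively compact open sets, so a leaf and its component have the same number of ends. A union of leaves, or of components, is called {\bf saturated}. A {\bf transversal} of a saturated set meets each of its leaves, or components, exactly once. Borel transversals pass between $\cL$ and $V$ by choosing a chart around a point, or the center of a chart.

We will use the following standard facts; see \cite{K,KM,KST}.
\begin{itemize}
\item A Borel set with countable sections is a countable union of Borel graphs, so choices among countably many candidates can be made in a Borel way. A Borel set with $\sigma$-compact sections has a Borel projection.
\item A locally finite Borel graph has a proper Borel coloring with countably many colors.
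\item (The marker lemma.) If all classes of a countable Borel equivalence relation are infinite, there is a decreasing sequence of Borel sets with empty intersection, each of which meets every class.
\end{itemize}

\begin{defn}
A {\bf drain} of a locally finite Borel graph on $V$ is a Borel map $f:V\to V$ which sends each vertex to a neighbor, and for which there is no infinite sequence $v_0,v_1,\dots$ with $f(v_{i+1})=v_i$ for all $i$.
\end{defn}

This is the same as a Borel spanning forest of one-ended trees. A drain has no cycles, and by K\"onig's lemma each vertex lies on the forward orbits of only finitely many vertices. We call $H\subset V$ {\bf forward closed} if $f(H)\subset H$. The sets
$$H_n=f^n(V)$$
are Borel and forward closed, and they decrease to the empty set. Hence a Borel object can be defined at $v$ in terms of its values on $f^{-1}(v)$, by recursion over the layers $H_n\setminus H_{n+1}$.

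Drains will be produced from the following lemma, which adapts an argument of \cite{CMT}.

\begin{lem}\label{lem:height}
Let $D\subset V$, $q:D\to D$ and $h:D\to\R$ be Borel. Suppose that $q$ sends each vertex to a neighbor, and that along every $q$-orbit $h$ is non-decreasing and not eventually constant. Then the union of the components which meet $D$ has a drain.
\end{lem}
\begin{proof}
We may assume that $h$ is bounded. Let $h_\infty(x)=\lim_i h(q^ix)$ and replace $h$ by $\lceil 1/(h_\infty-h)\rceil$. Now $h$ takes positive integer values and increases to infinity along orbits. At the vertices outside $D$ in the components under consideration put $h=0$, and let $q$ be the first step of a shortest path to $D$.

Call $x$ a child of $q(x)$ if $h(x)=h(q(x))$. This arranges the vertices in rooted, locally finite trees. Let $I$ be the set of vertices with infinitely many descendants. For $x\in I$ let $f(x)$ be a child of $x$ in $I$, and for $x\notin I$ let $f(x)=q(x)$.

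Suppose that $f(v_{i+1})=v_i$ for all $i$. Then $h(v_i)$ is eventually constant. From that point on, either $v_{i+1}$ is the parent of $v_i$ and both lie in $I$, or $v_{i+1}$ is a child of $v_i$ outside $I$. The first alternative cannot continue forever, because the tree has a root. Once the second occurs it occurs at every later step, inside a finite tree, which is impossible.
\end{proof}

\begin{cor}\label{cor:roots}
\begin{enumerate}[label=(\roman*)]
\item Given a Borel subforest consisting of rooted trees, the union of the components which contain an infinite tree has a drain.
\item Given a Borel set $S$, the union of the infinite components which meet $S$ in a finite non-empty set has a drain.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), let $D$ be the set of vertices with infinitely many descendants, let $q$ choose a child in $D$, and let $h$ be the depth. For (ii), apply (i) to the forest formed by the first steps of shortest paths to $S$.
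\end{proof}

\section{The construction}
Let $P$ be a Borel linear elliptic operator of positive order between two complex vector bundles of the same rank. We call $P$ {\bf admissible} if its formal adjoint has unique continuation: a solution of $P^*h=0$ on a connected open subset of a leaf vanishes identically once it vanishes on a non-empty open set. The operators $\Delta-\lambda$ are admissible by Aronszajn's theorem \cite{A}. So are $\bar\partial$ on Riemann surfaces and elliptic operators with real analytic coefficients.

In this section $P$ is admissible and $f$ is a drain of $\cG$. We suppress the bundles from the notation. From elliptic theory we need regularity and the existence of a parametrix \cite[Theorem 18.1.24]{H}: on an open set $\Omega$ there is a properly supported pseudodifferential operator $A$ of negative order such that $I-PA$ has a smooth kernel. The first part of the next lemma is the duality argument of Lax and Malgrange.

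\begin{lem}\label{lem:local}
Let $\Omega$ be a connected, relatively compact open subset of a leaf, and let $O\subset\Omega$ be open and non-empty.
\begin{enumerate}[label=(\roman*)]
\item The space $PC_c^\infty(\Omega)+C_c^\infty(O)$ is dense in $L^2(\Omega)$.
\item For every compact $K\subset\Omega$ and $\eps>0$ there is $C$ such that every smooth $g$ supported in $K$ can be written as
\begin{equation}\label{eq:local}
g=Pu+g'+r,\qquad \|u\|+\|g'\|\le C\|g\|,\qquad \|r\|\le\eps\|g\|,
\end{equation}
with $u,r\in C_c^\infty(\Omega)$ and $g'\in C_c^\infty(O)$.
\end{enumerate}
\end{lem}
\begin{proof}
An element of $L^2(\Omega)$ orthogonal to the space in (i) solves $P^*h=0$ and vanishes on $O$, so it is zero.

For (ii), write $PA=I-R$. On the $L^2$ sections supported in $K$, the operator $A$ is bounded into $L^2(\Omega)$ and $R$ is compact. By (i), $R$ is within $\eps$ in operator norm of a finite sum
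$$g\mapsto\sum_i\langle g,e_i\rangle(Pu_i+g_i'),\qquad u_i\in C_c^\infty(\Omega),\quad g_i'\in C_c^\infty(O).$$
Take $u=Ag+\sum\langle g,e_i\rangle u_i$ and $g'=\sum\langle g,e_i\rangle g'_i$.
\end{proof}

We will apply (ii) with
$$K=K_v,\qquad \Omega=\Omega_v:=W_v\cup W_{f(v)},\qquad O=U_{f(v)},$$
and the choices have to be Borel. Fix a countable set of test functions on $B_3$ which contains a dense subset of $C_c^\infty(O')$ for every open $O'\subset B_3$. Call a section on a leaf {\bf rational} if it is a finite sum of these functions, transplanted by charts. The rational sections on $L_v$ can be listed in a Borel way.

Let $C(v,\eps)$ be the least positive integer $C$ such that every non-zero rational $g$ supported in $K_v$ has a decomposition \eqref{eq:local} with rational $u,g'$ and with constants $C/2$ and $\eps/2$. It is finite by the lemma and is a Borel function. By approximation in $L^2$, every non-zero smooth $g$ supported in $K_v$ has a decomposition with rational $u,g'$ and with constants $C(v,\eps)$ and $\eps$. We always use the first such pair in the list, and we use $u=g'=0$ when $g=0$.

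By a {\bf source} we mean a Borel family $\{g_v\}_{v\in V}$ of smooth sections with $\supp g_v\subset K_v$. The next lemma sweeps a source once along the whole drain.

\begin{lem}\label{lem:sweep}
For every Borel $a:V\to(0,\infty)$ there is a Borel $\beta_a:V\to(0,\infty)$ with the following property. If $t>0$ and $\{g_v\}$ is a source with $\|g_v\|\le t\,a(v)$, then there are Borel sections $u$ and $r$ such that
$$\sum_v g_v=Pu+r,\qquad \|u\|_{W_v}\le t\beta_a(v),\qquad \|r\|_{W_v}\le \frac t2\quad\text{for all }v.$$
If $g_v=0$ outside a forward closed set $H$, then $u=0$ outside $W_H$.
\end{lem}
\begin{proof}
The sets $N(v)=\{x:\Omega_x\cap W_v\neq\emptyset\}$ are finite, and each $x$ belongs to finitely many of them. Put
$$\eta_x=\min\Big\{\frac1{2|N(v)|}: x\in N(v)\Big\}.$$
Define recursively along the drain
$$b_v=a(v)+\sum_{f(x)=v}C_xb_x,\qquad C_v=C(v,\eta_v/b_v).$$
These numbers depend neither on $t$ nor on the source.

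Again recursively, we form the section $G_v=g_v+\sum_{f(x)=v}g'_x$, which is supported in $K_v$, and decompose it by \eqref{eq:local} with $\eps=\eta_v/b_v$:
$$G_v=Pu_v+g_v'+r_v .$$
Induction gives
$$\|G_v\|\le tb_v,\qquad \|u_v\|+\|g'_v\|\le tC_vb_v,\qquad \|r_v\|\le t\eta_v .$$
Put $u=\sum u_v$ and $r=\sum r_v$. All sums are locally finite, and the terms $g'_v$ cancel when the decompositions are added. Thus $\sum g_v=Pu+r$. The estimates hold with $\beta_a(v)=\sum_{x\in N(v)}C_xb_x$.

If the source vanishes outside $H$, then by induction $G_v=0$ for $v\notin H$, while $\Omega_v\subset W_H$ for $v\in H$.
\end{proof}

The error $r$ is spread over the whole lamination, but it is uniformly small. Since $\beta_a$ does not depend on $t$, we can sweep the error away with the same constants, again and again. This proves the following theorem.

\begin{thm}\label{thm:solve}
If $\cG$ has a drain and $P$ is admissible, then $Pu=g$ has a Borel solution for every Borel section $g$.

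Moreover, there is a Borel function $\beta:V\to(0,\infty)$ with the following property. Let $H$ be Borel and forward closed, let $t>0$, and let $\{g_v\}$ be a source with $\|g_v\|\le t$ for $v\notin H$. Then $Pu=\sum g_v$ has a Borel solution such that
$$\|u\|_{W_v}\le t\beta(v)\qquad\text{whenever }\dist(v,H)>1 .$$
\end{thm}
\begin{proof}
The first statement is the case $H=V$, $g_v=\chi_vg$ of the second.

Apply Lemma \ref{lem:sweep} to the source $\{\mathbf 1_H(v)g_v\}$ with $a(v)=1+\|g_v\|/t$. We get $u^0$, vanishing outside $W_H$, and an error $r^0$. What is left of the right-hand side is the source
$$g^1_v=\mathbf 1_{V\setminus H}(v)g_v+\chi_vr^0,\qquad \|g_v^1\|\le2t .$$
Given a source $\{g^j_v\}$ with $\|g^j_v\|\le2^{2-j}t$, apply the lemma with $a\equiv1$ to get $u^j$ and $r^j$, and put $g^{j+1}_v=\chi_vr^j$. Then, for $j\ge1$,
$$P(u^0+\dots+u^j)=\sum_vg_v-r^j,\qquad \|u^j\|_{W_v}\le2^{2-j}t\beta_1(v),\qquad \|r^j\|_{W_v}\le2^{1-j}t .$$
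So $u=\sum_j u^j$ converges locally in $L^2$ on every leaf and is a weak solution. By elliptic regularity it has a smooth representative. This representative is Borel, since its values are limits of averages over small balls. The estimate holds with $\beta=4\beta_1$.
\end{proof}

We turn to solutions of $Pu=0$. Call a compact subset $Q$ of a leaf $L$ {\bf full} if no component of $L\setminus Q$ is relatively compact. The following is our substitute for Runge's theorem.

\begin{thm}\label{thm:runge}
Suppose that we are given, in a Borel way for $s\in V$, a full compact set $Q_s\subset L_s$, a section $\psi_s\in C_c^\infty(L_s)$ with $P\psi_s=0$ near $Q_s$, and a number $\eps(s)>0$. Let $N\ge1$ be an integer. Then there are a Borel partition $V=\bigcup_{j\ge1}S_j$ and integers $R_j$ such that for every $j$ and every Borel $S\subset S_j$ there is a Borel solution of $Pu=0$ satisfying
\begin{enumerate}[label=(\roman*)]
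\item $\|u-\psi_s\|_{Q_s}<\eps(s)$ for all $s\in S$;
\item $\|u\|_{W_v}\le\beta(v)/N$ whenever $\dist(v,S)>R_j$ and $\dist(v,H_N)>1$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $s$ and let $F_s$ be the finite set of $v$ for which $W_v$ meets $Q_s$. Let $n=n(s)\ge N$ be the least integer such that
$$\dist(F_s,H_n)>1\qquad\text{and}\qquad \frac1n\sum_{v\in F_s}\beta(v)<\eps(s).$$

Every component $D$ of $L_s\setminus Q_s$ contains $W_v$ for some $v\in H_n$. Indeed, $D$ meets $W_x$ for infinitely many $x$, and only finitely many vertices have a forward orbit which meets $F_s$. For any of the other $x$, the connected set $\bigcup_iW_{f^i(x)}$ misses $Q_s$ and therefore lies in $D$. We take $v=f^n(x)$.

The support of $P\psi_s$ meets finitely many components $D$, each in a compact set. In each of them we apply Lemma \ref{lem:local}(i), with $O=U_v$ for a vertex $v$ as above and with $\Omega\subset D$ containing this compact set. Subtracting from $\psi_s$ the resulting section, we obtain $\psi_s'\in C^\infty_c(L_s)$, equal to $\psi_s$ near $Q_s$, such that $P\psi_s'$ is a finite sum of sections supported in sets $U_v$ with $v\in H_n$, plus an error of norm less than $1/n$. Using rational sections makes these choices Borel. After splitting the error by the $\chi_v$ we have a finite sum
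$$P\psi'_s=\sum_vg_{s,v},\qquad \supp g_{s,v}\subset K_v,\qquad \|g_{s,v}\|\le\frac1n\ \text{ for }v\notin H_n .$$

Let $R(s)$ be the largest distance from $s$ to a vertex $v$ such that $g_{s,v}\ne0$ or $W_v$ meets $Q_s\cup\supp\psi'_s$. Using countable colorings of the powers of $\cG$, partition $V$ into Borel sets $S_j$ on which $n=n_j$ and $R=R_j$ are constant and whose points are more than $2R_j$ apart.

For $S\subset S_j$ put $\psi=\sum_{s\in S}\psi_s'$ and $g_v=\sum_{s\in S}g_{s,v}$. The last sum has at most one non-zero term, and $\psi=\psi_s$ on $Q_s$ for $s\in S$. Theorem \ref{thm:solve}, with $H=H_{n_j}$ and $t=1/n_j$, gives a solution of $Pu'=P\psi$. Then $u=\psi-u'$ satisfies (i) and (ii).
\end{proof}

\section{Harmonic and holomorphic functions}
We can now characterize the laminations on which these functions exist with no exceptional leaves. A {\bf divisor} on a lamination by Riemann surfaces is a Borel measurable map $\cL\to\Z$ whose support is closed and discrete in each leaf.

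\begin{thm}\label{thm:borel}
For a Borel lamination with a Borel Riemannian metric the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item The graph $\cG$ has a drain.
\item For every admissible $P$ and every Borel $g$, the equation $Pu=g$ has a Borel solution.
\item The equation $\Delta u=1$ has a Borel solution.
\item There is a Borel function which is harmonic and non-constant on every leaf.
\end{enumerate}
For a lamination by Riemann surfaces they are also equivalent to each of the following.
\begin{enumerate}[label=(\alph*),resume]
\item There is a Borel function which is holomorphic and non-constant on every leaf.
\item Every divisor is the divisor of a Borel measurable, leafwise meromorphic function.
\end{enumerate}
\end{thm}
\begin{proof}
Theorem \ref{thm:solve} gives (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) is clear.

To prove (a)$\Rightarrow$(d), let $h_s$ solve the Dirichlet problem in $\phi_s(B_2)$ with the first coordinate as boundary values. It depends continuously on the coefficients of the metric, so it is Borel in $s$. By unique continuation it is not constant on $Q_s=\overline{U_s}$. This set is full, since the leaf is non-compact and $d\ge2$. Let $\psi_s$ be a cutoff of $h_s$ equal to $h_s$ near $Q_s$, and let $\eps(s)=\inf_{c\in\C}\|h_s-c\|_{Q_s}$. Apply Theorem \ref{thm:runge}. On the leaves whose components meet $S_j$ and no earlier set of the partition, use the solution given by $S=S_j$.

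Each of (c), (d) and (e) provides a real Borel function $u$ with no local maximum on any leaf; if necessary we choose the real or the imaginary part leaf by leaf. Put $h(v)=\max_{K_v}u$. A point where this maximum is attained lies in some $U_{v'}$, and then $v'$ is a neighbor of $v$ with $h(v')>h(v)$. Lemma \ref{lem:height} gives (a).

For (f)$\Rightarrow$(e), prescribe simple zeros at the points $c_v=\phi_v(0)$.

It remains to prove (a)$\Rightarrow$(f). We combine the drain with the weak solutions of \cite[\S20, \S26]{F}. Say that $\Psi$ has weak divisor $\mathfrak d$ if, in a holomorphic coordinate $z$ centered at any point $a$, it equals $z^{\mathfrak d(a)}$ times a smooth function without zeros. For $a,b\in B_3$ put $\rho=\max(|a|,|b|)$, and choose, in a Borel way, $\theta\in C_c^\infty(B_3)$ equal to $1$ near $\{|z|\le\rho\}$. The function equal to
$$\frac{z-a}{z-b}\quad\text{for }|z|\le\rho,\qquad \exp\Big(\theta(z)\big[\log(1-a/z)-\log(1-b/z)\big]\Big)\quad\text{for }|z|>\rho$$
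has weak divisor $[a]-[b]$. Transplanting it by $\phi_v$ gives, for $a,b\in W_v$, a function $\Psi^v_{a,b}$ on $L_v$ which has weak divisor $[a]-[b]$ and equals $1$ outside $W_v$.

Given a divisor $\mathfrak d$, assign to each point $a$ of its support a vertex $v(a)$ with $a\in U_{v(a)}$. Choose points $c'_v\in W_v\cap W_{f(v)}$, and define integers recursively by
$$n_v=\sum_{v(a)=v}\mathfrak d(a)+\sum_{f(x)=v}n_x .$$
The product
$$\Psi=\prod_a\Big(\Psi^{v(a)}_{a,\,c_{v(a)}}\Big)^{\mathfrak d(a)}\ \prod_v\Big(\Psi^v_{c_v,\,c'_v}\,\Psi^{f(v)}_{c'_v,\,c_{f(v)}}\Big)^{n_v}$$
is locally finite. The auxiliary zeros and poles cancel, so its weak divisor is $\mathfrak d$. The form $\bar\partial\Psi/\Psi$ extends smoothly to all of $\cL$. Solve $\bar\partial u=\bar\partial\Psi/\Psi$ by Theorem \ref{thm:solve}. Then $e^{-u}\Psi$ is meromorphic with divisor $\mathfrak d$.
\end{proof}

\section{Drains Almost Everywhere}
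It is left to decide when a drain exists outside a null set. In this section $\cG$ is any locally finite Borel graph on a standard Borel space $V$, and $\nu$ is any Borel probability measure on $V$.

\subsection{Notation and the Main Proposition}
\begin{prop}\label{prop:drain}
Some saturated Borel set of full measure has a drain if and only if, after discarding a saturated null set, all components are infinite and the two-ended components have a Borel transversal.
\end{prop}

For measure preserving graphs this is a theorem of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}, who conjectured that invariance of the measure is not needed. Foliations often have no invariant measure, so we give a proof of the general case. As in \cite{CGMT}, the drain is assembled from sparse sets. We estimate their size by the ball-growing argument used for Steiner trees in \cite{AKR,GoW}. Spanning forests defined by Radon--Nikodym weights appear in \cite{CTT}.

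Replace $\nu$ by a convex combination of its images under a countable group which generates the connectedness relation, and then multiply it by a suitable positive density. The saturated null sets do not change. We may therefore assume that $\nu$ is quasi-invariant, so that null sets have null saturations, and that
$$\bar d:=\int\deg(x)\,d\nu(x)<\infty .$$
We discard saturated null sets freely. The Radon--Nikodym cocycle \cite[\S8]{KM} will be written as $w(y)/w(x)$, where the positive weight $w$ is defined on each component up to a constant factor. All our choices will depend only on ratios of weights, and so they will be Borel. For a finite set $K$ let $w(K)=\sum_{x\in K}w(x)$, and let $\partial K$ be the set of edges leaving $K$. For Borel $F\ge0$, with sums taken over a component,
\begin{equation}\label{eq:transport}
\int\sum_xF(x,y)\,d\nu(y)=\int\sum_yF(x,y)\frac{w(y)}{w(x)}\,d\nu(x).
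\end{equation}

Call $\cG$ {\bf undrained} if its components are infinite and every saturated Borel set with a drain is null. By Corollary \ref{cor:roots}, an undrained graph has the following properties.
\begin{enumerate}[label=(U\arabic*)]
\item In a Borel subforest of rooted trees, almost all trees are finite.
\item A Borel set meets almost every component in an empty or an infinite set.
\end{enumerate}

\subsection{On Sparse Sets with Infinite Components}
\begin{lem}\label{lem:sparse}
Let $\cG$ be undrained, with no two-ended component. Then there are Borel sets $A$ of arbitrarily small measure which meet almost every component and for which the induced graph $\cG|A$ has no finite component.
\end{lem}
\begin{proof}
Suppose that a component has $e$ ends, where $3\le e<\infty$. Any two finite connected sets whose complements have $e$ infinite components must meet. For otherwise the first set, together with $e-1$ of its infinite complementary components, would lie in a single complementary component of the second. Hence the smallest such sets have a finite union. By (U2), almost every component thus has one end or infinitely many.

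Fix an integer $k\ge1$. We will find $A$ with $\nu(A)\le(1+8\bar d)/k$.

\medskip
{\bf Step 1: capacities and hubs.} A bond is the set of edges between two complementary connected parts of a connected graph. In a locally finite graph, an edge $e$ lies in only finitely many bonds with at most $k$ edges \cite{TW}. This follows by induction on $k$: unless $e$ is a bridge, every bond through $e$ contains an edge of a fixed path joining the endpoints of $e$ without using $e$, and the rest of the bond is a bond of the graph with $e$ deleted.

Let $E_N$ be the set of edges of one-ended components which lie in a bond with at most $k$ edges whose finite side has at least $N$ vertices. These sets decrease to the empty set. For large $N$ the capacity $m=1+k\mathbf 1_{E_N}$ therefore satisfies
\begin{equation}\label{eq:cap}
\int\sum_{y\sim x}m(xy)\,d\nu(x)\le2\bar d .
\end{equation}

Call a finite connected set $Q$ a {\bf hub} if $\sum_{e\in\partial K}m(e)\ge k$ for every finite $K\supset Q$. All sufficiently large balls about a vertex are hubs. If there are infinitely many ends, the complement of a large ball has at least $k$ infinite components, and each contributes an edge to $\partial K$. If there is one end, let $|Q|\ge N$, take the component of $K$ containing $Q$, and add its finite complementary components. The boundary of the resulting set is a bond contained in $\partial K$. Either it has more than $k$ edges or it is contained in $E_N$.

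Let $Q_x$ be the smallest ball about $x$ which is a hub, and let $\omega(x)=\lceil w(Q_x)/w(x)\rceil$. By (U2), $\omega$ attains its minimum on almost every component infinitely often. Apply the marker lemma to the minimizers, separately for each value of the minimum. We get a Borel set $S_0$ which meets almost every component and satisfies $\int_{S_0}\omega\,d\nu<1/k$. By \eqref{eq:transport},
$$S=\bigcup_{x\in S_0}Q_x\qquad\text{satisfies}\qquad\nu(S)<\frac1k .$$

\medskip
{\bf Step 2: shortest paths.} Give the edge $xy$ the length $\ell(xy)=w(x)+w(y)$, and let $\delta(x)$ be the infimum of the lengths of paths from $x$ to $S$. For $x\notin S$ choose a neighbor $p(x)$ with
$$\delta(x)=\ell(x\,p(x))+\delta(p(x)).$$
Let $Z$ be the set of vertices whose $p$-orbit never reaches $S$. For $x\in Z$ the number $\sigma(x)=\sum_{i\ge0}w(p^ix)/w(x)$ is at most $\delta(x)/w(x)$, hence finite. For $y\in Z$ let $h(y)$ be the sum of $1/\sigma(x)$ over all $x$ whose orbit contains $y$. By \eqref{eq:transport}, $\int_Zh\,d\nu=\nu(Z)$. So $h$ is finite almost everywhere, and it increases strictly along $p$. By Lemma \ref{lem:height}, $Z$ is null. Thus $p$ defines a forest of trees rooted in $S$, and by (U1) we may assume that they are all finite.

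\medskip
{\bf Step 3: the set $A$.} For an edge $e=xy$ put $\tau(e)=0$ if $e$ belongs to this forest or has both endpoints in $S$. For the other edges put
$$\tau(e)=\tfrac12\big(\delta(x)+\ell(e)+\delta(y)\big),$$
and let $\gamma_e$ be the union of the $p$-paths from $x$ and $y$ to $S$. Then
\begin{equation}\label{eq:tau}
w(\gamma_e)\le2\tau(e),\qquad \tau(e)\le\delta(x)+\ell(e).
\end{equation}
Order the edges of each component by $\tau$, breaking ties by a Borel linear order. For a finite non-empty set $K$ in a component let $e_K$ be the first edge of $\partial K$. Let $\cK$ be the family of those $K$ for which $\tau(e_K)>0$ and which are connected by edges preceding $e_K$. Each $K\in\cK$ is a component of the graph of edges preceding $e_K$. Hence two members of $\cK$ are nested or disjoint. Define
$$A=S\cup\bigcup_{K\in\cK}\gamma_{e_K}.$$

Suppose that $\cG|A$ has a finite component $D$. The set $D'$ of vertices whose $p$-path ends in $D$ is finite and contains $D$. No edge with $\tau=0$ leaves it. Let $e=e_{D'}=xy$, with $x\in D'$. The component of $x$ in the graph of edges preceding $e$ is contained in $D'$, so it is a member $K$ of $\cK$ with $e_K=e$. The connected set $\gamma_e\subset A$ then meets $D$ and contains $y\notin D$. This is a contradiction.

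\medskip
{\bf Step 4: the measure of $A$.} For $K\in\cK$ let
$$E(K)=\{e_{K'}:K'\in\cK,\ K'\subset K\},\qquad\Gamma_K=\bigcup_{e\in E(K)}\gamma_e .$$
For $0<t<\tau(e_K)$, the set $K$ is a union of components of the graph $\{\tau\le t\}$. Let $n(t)$ be their number. Every edge of $E(K)$ other than $e_K$ lies inside $K$, and its endpoints are not joined by earlier edges. So those with $\tau>t$ form a forest on the $n(t)$ components. Counting $e_K$ as well, we get
$$\#\{e\in E(K):\tau(e)>t\}\le n(t).$$

Each of the $n(t)$ components $J$ contains a hub contained in $S$. The edges leaving $J_t=\{x\in J:\delta(x)\le t\}$ therefore have total capacity at least $k$. Such an edge $xy$, with $x\in J_t$, satisfies
$$\delta(x)\le t<\delta(x)+\ell(xy).$$
Indeed, if $y\in J$ then $t<\delta(y)$, and if $y\notin J$ then $t<\tau(xy)$ and \eqref{eq:tau} applies. Summing over $J$ and integrating in $t$ gives
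$$w(\Gamma_K)\le2\sum_{e\in E(K)}\tau(e)\le2\int_0^{\tau(e_K)}n(t)\,dt\le\frac2k\sum_{x\in K}\sum_{y\sim x}m(xy)\ell(xy)=\sum_{x\in K}w(x)\Phi(x),$$
where
$$\Phi(x)=\frac2k\sum_{y\sim x}m(xy)\Big(1+\frac{w(y)}{w(x)}\Big).$$
By \eqref{eq:transport} and \eqref{eq:cap}, $\int\Phi\,d\nu\le8\bar d/k$.

The maximal members among the sets of $\cK$ with at most $j$ vertices are pairwise disjoint. For such a member $K$, and for $x\in K$, $y\in\Gamma_K$, put
$$F(x,y)=\frac{w(x)\Phi(x)}{\sum_{x'\in K}w(x')\Phi(x')},$$
and let $F=0$ otherwise. Then \eqref{eq:transport} shows that the union of these $\Gamma_K$ has measure at most $\int\Phi\,d\nu$. Letting $j\to\infty$, we conclude that $\nu(A)\le(1+8\bar d)/k$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:drain}}
\begin{proof}
Assume first that the condition holds. The two-ended components have a drain by Corollary \ref{cor:roots}. The saturated Borel sets with a drain are closed under countable unions, so there is one of maximal measure which contains these components. Suppose that its complement has positive measure. After restricting to the complement and normalizing, Lemma \ref{lem:sparse} applies and gives sets $A_i$ with $\nu(A_i)<2^{-i}$.

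The first steps of shortest paths to $A_{i+1}$, in the graph distance, form a forest of rooted trees. They are finite by (U1). The marker lemma gives a sequence of subsets of $A_i$, decreasing to the empty set, each of which meets every component of $\cG|A_i$. Since the trees are finite, the unions of the forest paths from these subsets to $A_{i+1}$ also decrease to the empty set. Choose one such union of measure less than $2^{-i}$, and add it to $A_i$ to form a set $D_i$. Every vertex of $D_i$ is joined to $D_{i+1}$ by a path inside $D_i$.

By the Borel--Cantelli lemma we may assume that each vertex lies in finitely many $D_i$. On $D=\bigcup D_i$ define $h(x)=\max\{i:x\in D_i\}$. Let $q(x)$ be the first step of a shortest path inside $D_{h(x)}$ from $x$ to a vertex with a larger value of $h$. Lemma \ref{lem:height} now gives a drain almost everywhere, although the graph is undrained. This contradiction proves sufficiency.

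Conversely, let $f$ be a drain. Then all components are infinite. Let $h(v)$ be the number of vertices whose forward orbit contains $v$. In a two-ended component, call a finite connected set a separator if its complement has two infinite components. Let $Z$ be the union of those separators $F$ of the component which minimize $\sum_{v\in F}h(v)$. They have bounded size. Since $h$ is bounded on $Z$ and tends to infinity along forward orbits, the complement of $Z$ has an infinite component.

Each such component $D$ has a finite boundary. Otherwise a sequence of minimizing separators adjacent to $D$ would converge to one of the ends. Among three of them which are sufficiently far apart, the middle one would separate the neighbors of the first from those of the third, although $D$ is connected and avoids it. It follows also that there are at most two such components. The vertices adjacent to them form a finite non-empty set, chosen in a Borel way. Taking its least element in a Borel linear order gives a transversal.
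\end{proof}

\section{Arbitrary Measures and Arbitrary Free Actions}
\subsection{Measured Laminations}
Let $\mu$ be a Borel probability measure on a Borel lamination $\cL$. No invariance is assumed. A statement holds {\bf almost everywhere} if it holds on a saturated Borel set of full measure.

\begin{thm}\label{thm:main}
Let $\cL$ be a Borel lamination of dimension $d\ge2$ with a Borel Riemannian metric, and let $\mu$ be a probability measure on $\cL$. If one of the following statements holds almost everywhere, then they all do.
\begin{enumerate}[label=(\alph*)]
\item No leaf is compact, and the two-ended leaves have a Borel transversal.
\item For every admissible $P$ and every Borel $g$, the equation $Pu=g$ has a Borel solution.
\item The equation $\Delta u=1$ has a Borel solution.
\item There is a Borel function which is harmonic and non-constant on each leaf.
\end{enumerate}
For a lamination by Riemann surfaces one may add:
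\begin{enumerate}[label=(\alph*),resume]
\item There is a Borel function which is holomorphic and non-constant on each leaf.
\item Every divisor is the divisor of a Borel measurable, leafwise meromorphic function.
\end{enumerate}
If every saturated Borel set has measure $0$ or $1$ and every leaf has measure $0$, these statements hold almost everywhere if and only if the two-ended leaves form a null set.
\end{thm}
\begin{proof}
Push $\mu$ to $V$ by a Borel choice of a chart around each point. By Proposition \ref{prop:drain}, (a) holds almost everywhere exactly when there is a drain almost everywhere. Now apply Theorem \ref{thm:borel}.

Under the hypotheses of the last sentence, a saturated set with a Borel transversal is null, since otherwise the image of $\mu$ on the transversal would be a point mass. The compact leaves always have a Borel transversal. So (a) reduces to the stated condition.
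\end{proof}

\subsection{On the Existence of Solutions with Dense Orbits}
Let $G$ be a second countable Lie group, possibly discrete, which acts properly and cocompactly by isometries on a connected non-compact Riemannian manifold $M$ of dimension $d\ge2$. Let $P$ be a $G$-invariant admissible operator between Hermitian $G$-bundles on $M$. Denote by $\cS$ the separable Fr\'echet space of solutions of $Pu=0$ on $M$. By ellipticity, convergence in $\cS$ may be understood as local $L^2$, locally uniform, or $C^\infty$ convergence.

Let $G$ act freely on a standard probability space $(X,\mu)$, preserving $\mu$. After discarding a null set we take the action to be Borel and everywhere free. By \cite{K92} and \cite[\S2]{S}, there are a Borel set $Y\subset X$, a neighborhood $U$ of the identity and a compact set $C\subset G$ such that $(g,y)\mapsto gy$ is injective on $U\times Y$ and $CY=X$.

Consider
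$$\cL=(X\times M)/G,$$
whose leaves are copies of $M$. Choose a compact set $M_0$ with $GM_0=M$, and finitely many charts $\phi_i:B_4\to M$ with relatively compact images such that the $\phi_i(B_1)$ cover $C^{-1}M_0$. The charts $\phi_{(y,i)}(z)=[y,\phi_i(z)]$, $y\in Y$, make $\cL$ a Borel lamination. Indeed, each meets finitely many others, by properness and the choice of $U$, so $\cL$ is the quotient of $V\times B_4$ by a finite Borel equivalence relation. Borel solutions $u$ on $\cL$ correspond to equivariant Borel maps $x\mapsto u_x\in\cS$, by $u_x(m)=u([x,m])$.

Saturated Borel subsets of $V$ correspond to invariant Borel subsets of $X$. Push $\mu$ to $Y$ along the orbits, and then proceed as in Section 4.1. This gives a quasi-invariant probability measure $\nu$ on $V$ whose saturated null sets correspond to the invariant null sets of $\mu$. We note that
\begin{equation}\label{eq:rec}
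\text{a saturated set with a Borel transversal is null.}
\end{equation}
Indeed, the corresponding part of $X$ is a product $G\times T$. The projection of $\mu$ to $G$ is a finite left invariant measure on a non-compact group, so it vanishes.

\begin{thm}\label{thm:groups}
Let $G$, $M$ and $P$ be as above.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $M$ does not have two ends. Then for every free probability preserving action of $G$ on $(X,\mu)$ there is an equivariant measurable map $x\mapsto u_x\in\cS$ such that almost every $u_x$ has a dense orbit in $\cS$. The image of $\mu$ is an invariant probability measure carried by the solutions with dense orbits, and it is ergodic if $\mu$ is.
\item If $M$ has two ends, then every invariant probability measure on the harmonic functions on $M$ is carried by the constants.
\end{enumerate}
\end{thm}
\begin{proof}
(i) By Proposition \ref{prop:drain} we may assume that $\cG$ has a drain. Let $\cM$ be the space of Borel solutions on $\cL$, identified when they agree almost everywhere, with the metric
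$$\int\min\big(1,\|u-u'\|_{W_v}\big)\,d\nu(v).$$
By quasi-invariance, a Cauchy sequence has a subsequence which converges locally in $L^2$ on almost every leaf. So $\cM$ is complete. We will show that a generic element of $\cM$ has the required property.

For $p\in\cS$, a full compact set $Q\subset M$ and $\eps>0$, let $\mathcal O(p,Q,\eps)$ be the set of $u\in\cM$ such that
$$\mu\big(G\cdot\{y\in Y:\|u_y-p\|_Q<\eps\}\big)>1-\eps .$$
Passing to subsequences which converge on almost every leaf and using Fatou's lemma, we see that this set is open.

To see that it is dense, fix $u\in\cM$ and $N\ge1$. Take $\theta\in C_c^\infty(M)$ equal to $1$ near $Q$. For $s=(y,i)$ identify $L_s$ with $M$ by $m\mapsto[y,m]$, and put
$$Q_s=Q,\qquad \psi_s=\theta\,(p-u_y),\qquad\eps(s)=\eps .$$
Let $S_j$ and $R_j$ be given by Theorem \ref{thm:runge}. Let $Z_j$ be the union of the components which meet $S_j$ and no earlier set of the partition. By \eqref{eq:rec}, $S_j$ meets almost every component of $Z_j$ in an infinite set. The marker lemma and local finiteness give a Borel set $S'_j\subset S_j\cap Z_j$ which meets almost every component of $Z_j$ and whose $R_j$-neighborhood has measure less than $2^{-j}/N$.

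Define $u^N$ on the leaves of $Z_j$ to be the solution which Theorem \ref{thm:runge} associates with $S'_j$. By its property (i), $u+u^N\in\mathcal O(p,Q,\eps)$. By its property (ii), $\|u^N\|_{W_v}\le\beta(v)/N$ outside a set of measure at most
$$\frac1N+\nu\{v:\dist(v,H_N)\le1\}.$$
This tends to $0$, and $\beta$ does not depend on $N$. Hence $u^N\to0$ in $\cM$, which proves density.

Let $p$ run over a countable dense subset of $\cS$, $Q$ over an exhaustion of $M$ by full compact sets, and $\eps$ over the positive rationals. By Baire's theorem some $u$ lies in all the corresponding sets. For this $u$, almost every $u_x$ has a dense orbit.

(ii) Suppose that an invariant measure charges the non-constant harmonic functions. Restrict it to them and normalize. Let $X$ be the product of this system with a free probability preserving action of $G$, which exists by \cite{AEG}. Evaluation of the first coordinate gives a Borel function on $\cL$ which is harmonic and non-constant on every leaf. By Theorem \ref{thm:borel} there is a drain, and by Proposition \ref{prop:drain} there is a Borel transversal almost everywhere. This contradicts \eqref{eq:rec}.
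\end{proof}

For $M=G=\C$ and $P=\bar\partial$, part (i) is the one-variable theorem of Gl\"ucksam and Weiss. It applies equally to holomorphic functions on every infinite regular covering of a compact Riemann surface whose deck group is not virtually $\Z$. It also applies to the solutions of $\Delta u=\lambda u$, for any $\lambda\in\C$, on every one-ended connected Lie group with a left invariant metric and on every symmetric space of non-compact type, such as $SL_3(\R)/SO(3)$.

We end with two limits of the results.

\begin{rmk}
For holomorphic functions of several variables the number of ends no longer decides, and our theorems do not include the result of \cite{GW} for $\C^d$, $d\ge2$. Let $\Z^2$ act on the one-ended Stein manifold $(\C^*)^2$ by $(z,w)\mapsto(2^jz,2^kw)$. Applying Theorem \ref{thm:groups}(ii) on a countable dense family of horizontal and vertical copies of $\C^*$ shows that every invariant probability measure on the holomorphic functions is carried by the constants.
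\end{rmk}

\begin{rmk}
The null set in Theorem \ref{thm:main} cannot be dropped. Let the free group $\mathbb F_2$ act on its domain of discontinuity $M$ as a classical Schottky group. The translates of a compact fundamental domain $M_0$ bounded by four circles are arranged as the Cayley tree. Let $X$ be the free part of the shift $\N^{\mathbb F_2}$, and suppose that $x\mapsto u_x$ is an equivariant Borel map from all of $X$ to non-constant harmonic functions. Then $h(x)=\max_{M_0}u_x$, formed with a non-constant real or imaginary part, has no local maximum in the $4$-regular graph of the action. By Lemma \ref{lem:height} this graph has a drain. Coloring each vertex before its image, as in \cite{CMT}, gives a proper Borel coloring with four colors. But Marks \cite{Ma} proved that five are needed.
\end{rmk}

\end{document}
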